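\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calG}{{\mathcal G}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title{An effective limiting absorption principle for the Schr\"odinger equation with $L^p$ potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $R_V(z)=(-\Delta+V-z)^{-1}$ on $\R^d$, $d\ge2$. Agmon's limiting absorption principle~\cite{Ag} bounds $R_V(\lambda^2+i\eps)$ between weighted $L^2$ spaces, uniformly in $\eps>0$, for short range potentials. For $V=0$ it has a translation invariant counterpart, due to Kenig, Ruiz and Sogge~\cite{KRS} (see~\cite{Fr} for $d=2$):
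\begin{equation}\label{eq:KRS}
\sup_{\eps>0}\|R_0(\lambda^2+i\eps)\|_{q_d'\to q_d}\le C\lambda^{-\frac2{d+1}},\qquad q_d=\frac{2d+2}{d-1}.
\end{equation}
Goldberg and Schlag~\cite{GS} extended this to real $V\in L^{\frac32}\cap L^p(\R^3)$, $p>\frac32$, in the form
\begin{equation}\label{eq:GS}
\sup_{0<\eps<1}\|R_V(\lambda^2+i\eps)\|_{\frac43\to4}\le C(\lambda_0,V)\,\lambda^{-\frac12},\qquad\lambda\ge\lambda_0>0.
\end{equation}
Their constant comes from the Fredholm alternative, which gives no information on its size. We show that it is controlled by a Lebesgue norm of $V$ alone, and we give an explicit bound.

Put $p_d=\frac{d+1}2$, fix $\frac d2<p\le p_d$, and define the measure
\[
\mu_\lambda(E)=\lambda^d\int_E\min\big(|\lambda^{-2}V|^{p},|\lambda^{-2}V|^{p_d}\big)\,dx .
\]
It is finite exactly when $V\in L^p+L^{p_d}$, and it is nonincreasing in $\lambda$.

\begin{theorem}\label{thm:main}
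There are constants $A,C$, depending only on $d$ and $p$, such that for all real-valued $V\in L^p(\R^d)+L^{p_d}(\R^d)$ and all $\lambda>0$,
\begin{equation}\label{eq:main}
\sup_{\eps>0}\|R_V(\lambda^2+i\eps)\|_{q_d'\to q_d}\le\lambda^{-\frac2{d+1}}\exp\big(C(1+\mu_\lambda(\R^d))^A\big).
\end{equation}
\end{theorem}

Thus \eqref{eq:GS} holds for all real $V\in L^p(\R^3)$, $\frac32<p\le2$, with
\[
C(\lambda_0,V)=\exp\big(C(1+\lambda_0^{3-2p}\|V\|_p^p)^A\big).
\]

The qualitative theory is well developed. Ionescu and Schlag~\cite{IS} proved a limiting absorption principle away from eigenvalues for a class of perturbations that contains ours, as well as $L^{d/2}$ when $d\ge3$. Koch and Tataru~\cite{KT2}, following Ionescu and Jerison~\cite{IJ}, excluded positive eigenvalues up to the exponent $p_d$. Frank and Sabin~\cite{FSa} obtained a version in Schatten classes, and Huang, Yao and Zheng~\cite{HYZ} reached $\lambda_0=0$ under a spectral condition at zero. For large potentials all of these resolvent bounds rest on compactness. Effective bounds are known under pointwise decay or support conditions, see Rodnianski and Tao~\cite{RT} and, in the semiclassical setting, \cite{KV}, \cite{Sh}. It is remarked in~\cite{RT} that integral conditions on $V$ would be natural. To our knowledge, even the finiteness of the left-hand side of~\eqref{eq:main}, uniformly over large balls in $L^p$, is new. Such balls are far from compact, since a potential may split into many pieces or spread over long tubes.

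One would like to have $A=1$ in~\eqref{eq:main}. We prove this for potentials that are spread out.

\begin{theorem}\label{thm:diffuse}
There are $c,C>0$, depending only on $d$ and $p$, with the following property. Let $V$ be real-valued, $N\ge1$, $\mu_\lambda(\R^d)\le N$, and suppose that every ball of radius $CN^{10}/\lambda$ has $\mu_\lambda$-measure at most $c$. Then
\[
\sup_{\eps>0}\|R_V(\lambda^2+i\eps)\|_{q_d'\to q_d}\le\lambda^{-\frac2{d+1}}e^{CN}.
\]
\end{theorem}

The next statement shows that Theorem~\ref{thm:diffuse} is optimal, that $A\ge1$ is necessary in Theorem~\ref{thm:main}, and that for $d\ge3$ neither end of the range of $p$ can be improved.

\begin{prop}\label{prop:sharp}
Let $\mathcal R(V)=\sup_{\eps>0}\|R_V(1+i\eps)\|_{q_d'\to q_d}$.

\noindent 1. For every large $N$ there are real $V$, with $\|V\|_{p_d}^{p_d}\le N$ and $\|V\|_\infty$ arbitrarily small, such that $\mathcal R(V)\ge e^{cN}$. Here $c=c(d)>0$.

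\noindent 2. If $s>p_d$, or if $s=\frac d2$ and $d\ge3$, then $\mathcal R$ is unbounded on a bounded set of real potentials in $L^s(\R^d)$.
\end{prop}

We do not know whether $A=1$ is admissible for all potentials. The value given by our proof is computable but large.

The proof uses neither compactness of $R_0V$ nor the absence of embedded eigenvalues. Given an approximate solution $u$ of $(-\Delta+V-1)u=0$ with a small far field, we find a half-space that carries a definite part of the potential and on which $u$ is very small. We delete that part of $V$ and repeat. Several tools come from earlier work. The kernel in Lemma~\ref{lem:kernel} is a smoothed form of Faddeev's directional Green function~\cite{Fa}. Lemma~\ref{lem:carl} combines H\"ormander's commutator method~\cite{Ho} with a local parametrix, in the spirit of~\cite{KT1}, using norms like those of~\cite{HT}. The idea of letting the solution select the Carleman weight goes back to Wolff~\cite{Wo}.

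Section~\ref{sec:free} contains the estimates for the free operator. Section~\ref{sec:approx} constructs the half-space, and Section~\ref{sec:perturb} derives the two theorems. Proposition~\ref{prop:sharp} is proved in Section~\ref{sec:more}.

\section{The free resolvent}\label{sec:free}

By scaling we take $\lambda=1$, and write $\mu=\mu_1$, $P=-\Delta-1$, $R_0=R_0(1+i0)$. Constants depend only on $d$ and $p$. Let $q=\frac{2p}{p-1}$, $b=2-\frac dp>0$, and
\[
X=L^{q_d'}+L^{q'},\qquad Y=X^*=L^{q_d}\cap L^q .
\]
We write $\|u\|_{Y(E)}=\|1_Eu\|_Y$, and likewise for $X$. Then $H^1\subset Y$, $X\subset H^{-1}$, and by H\"older's inequality
\begin{equation}\label{eq:holder}
\|Vu\|_{X(E)}\le\big(\mu(E)^{1/p}+\mu(E)^{1/p_d}\big)\|u\|_{Y(E)}.
\end{equation}
We use \eqref{eq:KRS} and the Stein--Tomas theorem~\cite{St} in the form
\begin{equation}\label{eq:free}
\|R_0g\|_Y\les\|g\|_X,\qquad \|\hat g\|_{L^2(rS^{d-1})}\les\|g\|_X\quad(\tfrac12\le r\le2).
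\end{equation}
The passage to $X$ and $Y$ follows from Bernstein's inequality at bounded frequencies and from the above embeddings at high frequencies. We abbreviate $\|\hat g\|_S=\|\hat g\|_{L^2(S^{d-1})}$.

When $\|\hat g\|_S$ is small, $R_0$ can be replaced by a kernel that is very small in a prescribed cone.

\begin{lemma}\label{lem:kernel}
For $|\nu|=1$ and $0<\kappa<\frac12$ there is a kernel $\calG$ such that
\[
\|\calG*g\|_Y\les\|g\|_X,\qquad\|R_0g-\calG*g\|_Y\les\|\hat g\|_S,
\]
and $|\calG(x)|\les\kappa^{-2}e^{-c\kappa\sqrt{|x|}}$ whenever $\nu\cdot x\ge\kappa|x|$ and $|x|\ge1$.
\end{lemma}
\begin{proof}
Fix $\chi$ with $\chi=0$ on $(-\infty,-1]$, $\chi=1$ on $[1,\infty)$ and $|\chi^{(j)}|\le C^{j+1}(j!)^2$. Put
\[
\calG(x)=R_0(x)-\frac{i\pi}{(2\pi)^d}\int_{S^{d-1}}\chi(2\nu\cdot\omega/\kappa)e^{ix\cdot\omega}\,d\omega .
\]
The first two bounds follow from \eqref{eq:free} and duality. With $c_d=i\pi(2\pi)^{-d}|S^{d-2}|$, Hankel's integral gives
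\[
R_0(x)=-c_d\int_1^{1+i\infty}e^{i|x|t}(1-t^2)^{\frac{d-3}2}\,dt .
\]
Let $\nu\cdot x\ge\kappa|x|$, and let $\bar\chi(t)$ be the mean of $\chi(2\nu\cdot\omega/\kappa)$ over $\{\omega\cdot x=t|x|\}$. Then $\bar\chi=0$ for $t\le-1+\kappa^2/8$ and $\bar\chi=1$ for $t\ge1-\kappa^2/8$. By Cauchy's theorem,
\[
\calG(x)=-c_d\int\bar\chi(t)(1-t^2)^{\frac{d-3}2}e^{i|x|t}\,dt,
\]
where the contour runs from $-1$ to $t_0=1-\kappa^2/16$ and then to $t_0+i\infty$, with $\bar\chi=1$ on the vertical ray.

Now $\bar\chi$ is an average of the functions $\chi\big(2\kappa^{-1}(t\,\nu\cdot x/|x|+\sqrt{1-t^2}\,\nu\cdot e)\big)$, over unit vectors $e\perp x$. The argument of $\chi$ is holomorphic, with derivative $O(\kappa^{-2})$, within distance $\kappa^2/32$ of $[-t_0,t_0]$. Gevrey bounds are preserved under analytic substitutions, so the $j$th derivative of the amplitude is at most $(C\kappa^{-2})^{j+1}(j!)^2\la t\ra^d$ along the contour. The amplitude is holomorphic near $t_0$, so $j$ integrations by parts produce no boundary terms. They give $|\calG(x)|\les\kappa^{-2}(C\kappa^{-2}/|x|)^j(j!)^2$. Take $j=\lfloor c\kappa\sqrt{|x|}\rfloor$ with $c$ small.
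\end{proof}

We apply this to the pyramids
\[
\Gamma(\theta,s)=\{x=(x_1,x'):\ x_1+\theta|x'|_\infty\le s\}.
\]

\begin{lemma}\label{lem:cone}
Let $K$ be large, $0\le\theta'\le\theta-\frac1{4K^2}$, $\theta\le1$ and $s'\ge s+K^7$. Then
\[
\|R_0g\|_{Y(\Gamma(\theta',s')^c)}\les\|g\|_{X(\Gamma(\theta,s)^c)}+\|\hat g\|_S+e^{-2K}\|g\|_X .
\]
\end{lemma}
\begin{proof}
Split $\Gamma(\theta',s')^c$ into $2(d-1)$ pieces on which $|x'|_\infty=\pm x_j$. Consider the piece where $|x'|_\infty=x_2$, and let $\nu_0=e_1+\frac12(\theta+\theta')e_2$. For $x$ in this piece and $z\in\Gamma(\theta,s)$,
\[
\nu_0\cdot(x-z)\ge K^7+|x'-z'|_\infty/(8K^2).
\]
Hence $|x-z|\ge K^7/2$, and $x-z$ lies in the cone of Lemma~\ref{lem:kernel} with $\nu=\nu_0/|\nu_0|$ and $\kappa=cK^{-2}$. On this region the $L^1\cap L^\infty$ norm of $\calG$ is at most $e^{-2K}$. Use Young's inequality for $1_{\Gamma(\theta,s)}g$, and the first bound of Lemma~\ref{lem:kernel} for the rest of $g$.
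\end{proof}

The last estimate of this section is a local Carleman inequality that is uniform in the slope of the weight. Let $\la k\ra=(1+|k|^2)^{1/2}$. A real symmetric matrix $Q$ is called \emph{admissible at} $k\ne0$ if
\[
Qe\cdot e+\la k\ra^{-2}Qk\cdot k\ge0\quad\text{for all unit vectors }e\perp k .
\]

\begin{lemma}\label{lem:carl}
Let $M$ be large, $\Theta\ge1$, and let $Q$ be admissible at $k$, with $\|Q\|\le\Theta L^{-2}$ and $|k|L\ge\Theta^2M^2$. Put $\phi(x)=k\cdot x+Qx\cdot x+\frac12L^{-2}|x|^2$ and $P_\phi=e^\phi Pe^{-\phi}$. Then for $v\in C_c^\infty(B(0,ML/2))$,
\[
\|v\|_Y\les\la k\ra^{-b}\,\Theta^2M^2\log(\la k\ra L)\,\|P_\phi v\|_X .
\]
\end{lemma}
\begin{proof}
Dilating by $\la k\ra$ replaces $k,L$ by $k/\la k\ra,\la k\ra L$ and accounts for the factor $\la k\ra^{-b}$. So assume $|k|<1$ and
\[
P_\phi=(-\Delta-1+|k|^2-|\nabla\phi|^2)+(2\nabla\phi\cdot\nabla+\Delta\phi).
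\]
Admissibility now means that $Q\xi\cdot\xi+Qk\cdot k\ge0$ on $\Sigma=S^{d-1}\cap k^\perp$. Let $P_k(\xi)=|\xi|^2-1+2ik\cdot\xi$ and $W=|P_k|+L^{-1}$. On $B(0,ML)$ we have $|\nabla\phi-k|\les\Theta M/L$, and so
\begin{equation}\label{eq:pert}
\|(P_\phi-P_k(D))w\|_{L^2(B(0,ML))}\les\Theta ML^{-1}\|w\|_{H^1}.
\end{equation}

Let $w\in C_c^\infty(B(0,ML))$. Commuting the symmetric and antisymmetric parts of $P_\phi$ gives
\[
\|P_\phi w\|_2^2\ge4\int\big(\phi''\nabla w\cdot\nabla\bar w+(\phi''\nabla\phi\cdot\nabla\phi)|w|^2\big).
\]
Replacing $\nabla\phi$ by $k$ costs $O(M^{-1}L^{-2})\|w\|_2^2$. Since $\phi''=2Q+L^{-2}I$ and ${\rm dist}(\xi,\Sigma)\les|P_k(\xi)|/|k|$,
\[
\phi''\xi\cdot\xi+\phi''k\cdot k\ge L^{-2}\big(\tfrac14\la\xi\ra^2-C\Theta^2{\rm dist}(\xi,\Sigma)^2\big)\ge\frac{\la\xi\ra^2}{4L^2}-\frac{C|P_k(\xi)|^2}{\Theta^2M^4}.
\]
By Plancherel and \eqref{eq:pert} we obtain $L^{-1}\|w\|_{H^1}\les\|P_\phi w\|_2$ for large $M$, and then
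\begin{equation}\label{eq:L2}
\|W(D)w\|_2\les\Theta M\|P_\phi w\|_2 .
\end{equation}

Put $h=P_\phi v$ and $\mathcal H=\|W(D)^{-1/2}h\|_2$. Define $v_1$ by $\hat v_1=1_{\{|P_k|\ge1/L\}}\hat h/P_k$. As $W\gtrsim\la\xi\ra^2/L$,
\[
\|W(D)^{1/2}v_1\|_2+L^{-1/2}\|v_1\|_{H^1}+L^{1/2}\|P_k(D)v_1-h\|_2\les\mathcal H .
\]
Let $\chi$ be a standard cutoff to $B(0,ML)$, equal to one on $B(0,ML/2)$, and $w=v-\chi v_1$. By \eqref{eq:pert}, $\|P_\phi w\|_2\les\Theta ML^{-1/2}\mathcal H$. So \eqref{eq:L2} yields $\|W(D)^{1/2}w\|_2\les\Theta^2M^2\mathcal H$.

Finally $W\ge\big||\xi|^2-1\big|+L^{-1}$. Polar coordinates, \eqref{eq:free} and $X\subset H^{-1}$ show that $W(D)^{-1/2}:X\to L^2$ has norm $O(\sqrt{\log L})$. The same holds for $L^2\to Y$ by duality. Apply these bounds to $h$, $w$ and $v_1$.
\end{proof}

\section{Approximate solutions}\label{sec:approx}

Throughout this section $K$ is large, $M=\log K$, and $V$ is a complex potential with $\mu(\R^d)\le N$, where $1\le N\le K$. We assume that $g\in C_c^\infty$, $u=R_0g$, and
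\begin{equation}\label{eq:stand}
\|u\|_Y=1,\qquad\|g+Vu\|_X+\|\hat g\|_S\le e^{-K}.
\end{equation}
These assumptions are invariant under rigid motions. The size of $u$ is recorded by the continuous function
\[
\psi(x)=\log\big(\|u\|_{Y(B(x,1/K))}+e^{-K}\big),\qquad-K\le\psi\le1 .
\]
The first two lemmas show that some potential must be present wherever
\begin{equation}\label{eq:touch}
\psi(x_0+x)+k\cdot x+Qx\cdot x+a|x|^2\le\psi(x_0)\quad\text{for }|x|\le r,
\end{equation}
with $Q$ admissible at $k$.

\begin{lemma}\label{lem:touch}
Let $k,Q,L,\Theta$ be as in Lemma~\ref{lem:carl}, with $|k|\le2K$ and $L\le K^{10}$. If \eqref{eq:touch} holds with $a=L^{-2}$ and $r=ML$, then
\[
\mu(B(x_0,ML))\ge2\la k\ra^b(\Theta M)^{-3d}.
\]
\end{lemma}
\begin{proof}
Take $x_0=0$ and $\phi$ as in Lemma~\ref{lem:carl}. It varies by $O(1)$ on balls of radius $1/K$ in $B(0,ML)$. We have $\phi\ge0.9|k|ML$ at $x=MLk/|k|$, and $\phi\le0.6|k|ML$ on $B(0,ML/2)$. Since $\psi\ge-K$, \eqref{eq:touch} implies
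\begin{equation}\label{eq:floor}
e^{-K+\phi}\le e^{\psi(0)-M^2}\quad\text{on }B(0,ML/2).
\end{equation}
Let $v=\chi e^\phi u$, where $\chi$ is a standard cutoff to $B(0,ML/2)$, equal to one on $B(0,ML/4)$. By \eqref{eq:floor} at the origin, $\|v\|_Y\gtrsim e^{\psi(0)}$. Moreover
\[
P_\phi v=-Vv+\chi e^\phi(g+Vu)-e^\phi[\Delta,\chi]u .
\]
The second term is controlled by \eqref{eq:stand} and \eqref{eq:floor}. On the support of the third, $\psi+\phi\le\psi(0)-M^2/32$. Caccioppoli's inequality, \eqref{eq:holder} and $N\le K$ give $\|u\|_{H^1(B(x,1/(2K)))}\les Ke^{\psi(x)}$. Summing over at most $K^C$ such balls, both terms have $X$ norm at most $K^Ce^{-M^2/32}\|v\|_Y$.

This error is smaller than any power of $1/K$, so it can be absorbed in Lemma~\ref{lem:carl}. With $m=\mu(B(0,ML))$ we get $m^{1/p}+m^{1/p_d}\gtrsim\la k\ra^b\Theta^{-2}M^{-3}$. The claim follows because $1<p\le p_d<d$.
\end{proof}

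When $ar^2$ is large, the loss in $\Theta$ can be removed. This is done by adding a convex function built from $\mu$.

\begin{lemma}\label{lem:improve}
Let $\Theta\ge\max(N,M)$. Suppose that \eqref{eq:touch} holds with $Q$ admissible at $k$, and
\[
\|Q\|\le\Theta a,\qquad ar\le|k|\le K,\qquad r\le K^{10},\qquad ar^2\ge\Theta^{24d}.
\]
Then $\mu(B(x_0,r))\ge\la k\ra^bM^{-3d}$.
\end{lemma}
\begin{proof}
Take $x_0=0$, $r_1=r\Theta^{-3}$, $L=2a^{-1/2}$ and $\rho=ML\le r_1/2$. The function
\[
U(x)=\frac{ar_1}{8N}\int_{B(0,r)}(\rho^2+|x-z|^2)^{1/2}\,d\mu(z)
\]
is convex, and $|\nabla U|\le ar_1/8$. Let $x_*$ maximize $\psi+k\cdot x+Qx\cdot x+\frac a2|x|^2+U$ on $|x|\le r_1$. By \eqref{eq:touch}, $\frac a2|x_*|^2\le U(x_*)-U(0)$, so $|x_*|\le r_1/4$. Thus for $|x|\le\rho$,
\begin{equation}\label{eq:star}
\psi(x_*+x)+k'\cdot x+Qx\cdot x+\tfrac a2|x|^2+U_*(x)\le\psi(x_*).
\end{equation}
Here $U_*(x)=U(x_*+x)-U(x_*)-\nabla U(x_*)\cdot x\ge0$, and $|k'-k|\le\Theta ar_1\le\Theta^{-2}|k|$.

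Passing from $k$ to $k'$ changes the expression in the definition of admissibility by $O(\Theta^{-2}\|Q\|)=O(a/\Theta)$. Hence $Q+\frac a4I$ is admissible at $k'$. Also $|k'|L\ge r\sqrt a\ge\Theta^{12d}$. Lemma~\ref{lem:touch}, with $5\Theta$ in place of $\Theta$, gives $\mu(B(x_*,\rho))\ge\Theta^{-7d}$. Therefore, on $B(x_*,\rho)$,
\[
U''\gtrsim\frac{ar_1}{N\rho}\,\Theta^{-7d}I\gtrsim a\,\Theta^{5d-5}I .
\]
It follows that $U_*(x)+Qx\cdot x\ge0$ for $|x|\le\rho$, and both terms may be dropped from \eqref{eq:star}. Now apply Lemma~\ref{lem:touch} again, with $Q=0$ and $\Theta=1$.
\end{proof}

Next we show that \eqref{eq:touch} cannot occur at all on a large scale, unless the slope is very small. The argument passes to smaller regions, in which either the mass of $\mu$ drops or the slope eventually grows. For $k\ne0$ put
\[
\hat k=k/|k|,\qquad t_k=|k|/\la k\ra,\qquad S_k=I-(1-t_k)\,\hat k\otimes\hat k .
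\]
Let $\calP$ be the convex cone of symmetric matrices whose trace on every two-dimensional subspace is nonnegative. It contains $I-2e\otimes e$ for $|e|=1$. If $G\in\calP$, then $S_k^{-1}GS_k^{-1}$ is admissible at $k$.

Let $\sigma_0$ be a small constant, fixed in the next lemma. A \emph{contact} is a quadruple $(x,k,r,\sigma)$, with $0<\sigma\le\sigma_0$, such that
\begin{equation}\label{eq:contact}
\psi(x+rS_ky)+rt_k|k|\big(\hat k\cdot y+Gy\cdot y+\sigma|y|^2\big)\le\psi(x)\quad\text{for }|y|\le1,
\end{equation}
for some $G\in\calP$ with $\|G\|^2\le\sigma_0\sigma$. Its \emph{mass} is the $\mu$-measure of the ellipsoid $x+rS_kB(0,1)$.

\begin{lemma}\label{lem:step}
There are $\sigma_0,c>0$ such that every contact gives rise to a contact $(x',k',r',\sigma')$ with $cr\le r'\le r$ and $\frac12|k|\le|k'|\le2|k|$, whose ellipsoid lies in the original one, and for which one of the following holds:

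\noindent (a) the mass is at most half the original mass, and $\sigma'\ge c\sigma$;

\noindent (b) $\sigma'=\min(2\sigma,\sigma_0)$, and if $\sigma=\sigma_0$ then $|k'|\ge(1+\sigma_0)|k|$.
\end{lemma}
\begin{proof}
Set
\[
\Phi(y)=\frac1\sigma\Big(\frac{\psi(x+rS_ky)-\psi(x)}{rt_k|k|}+\hat k\cdot y+Gy\cdot y\Big).
\]
Then $\Phi(0)=0$ and $\Phi(y)\le-|y|^2$ for $|y|\le1$. In each case below we find a ball $B(y_*,2\rho)\subset B(0,1)$ such that
\begin{equation}\label{eq:zoom}
\Phi(y_*+z)+\eta\cdot z+G_1z\cdot z+\alpha|z|^2\le\Phi(y_*)\quad\text{for }|z|\le2\rho .
\end{equation}
Here $G_1\in\calP$, the positive constants $\rho,\alpha$ are independent of $\sigma_0$, and $|\eta|+\|G_1\|\le C$ with $C$ independent of $\rho$ and $\sigma_0$.

We first explain how \eqref{eq:zoom} produces a new contact. Put $x'=x+rS_ky_*$, $\zeta=2Gy_*+\sigma\eta$ and $G_2=G+\sigma G_1\in\calP$. Then $|\zeta|+\|G_2\|\les\sqrt{\sigma_0\sigma}$, and \eqref{eq:zoom} reads
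\[
\psi(x'+rS_kz)+rt_k|k|\big((\hat k+\zeta)\cdot z+G_2z\cdot z+\alpha\sigma|z|^2\big)\le\psi(x').
\]
Define $k'$ by $S_kk'=t_k|k|(\hat k+\zeta)$. Then $k'\cdot\hat k=|k|(1+\zeta\cdot\hat k)$, and the component of $k'$ orthogonal to $k$ has length at most $t_k|k||\zeta|$. So $|k'|/|k|$ and $t_{k'}/t_k$ are $1+O(|\zeta|)$, and $|\hat k'-\hat k|\les t_k|\zeta|$. Consequently $S_k^{-1}S_{k'}=I+O(|\zeta|)$.

Substitute $z=\rho S_k^{-1}S_{k'}y$. Replacing $z$ by $\rho y$ in the quadratic terms costs $O(\sigma_0\sigma)\rho^2|y|^2$. If $\sigma_0$ is small, we obtain \eqref{eq:contact} for $(x',k',\rho r,\sigma')$ and a positive multiple $G'$ of $G_2$, with
\begin{equation}\label{eq:new}
\|G'\|\le2\rho\|G_2\|\quad\text{and any}\quad\sigma'\le\rho\alpha\sigma/2 .
\end{equation}
The new ellipsoid lies in the image of $B(y_*,2\rho)$.

Let $R=10^{-6}$, and identify $\mu$ with its pullback under $y\mapsto x+rS_ky$.

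\emph{Case 1: $B(0,R/8)$ carries at most half of the mass.} Then \eqref{eq:zoom} holds with $y_*=\eta=0$, $G_1=0$, $\alpha=\frac1{64}$ and any $\rho\le R/16$.

If we are not in Case 1, let $y_0$ maximize $\Phi(y)+\frac14|y|^{1/2}$ on $|y|\le1$. The maximum is nonnegative, so $|y_0|^{3/2}\le\frac14$.

\emph{Case 2: $|y_0|\ge R/4$.} With $e=y_0/|y_0|$, the quadratic Taylor term of $\frac14|y|^{1/2}$ at $y_0$ has the matrix
\[
\tfrac1{16}|y_0|^{-3/2}\big(\tfrac34(I-2e\otimes e)+\tfrac14I\big).
\]
So for small $\rho$, \eqref{eq:zoom} holds with $y_*=y_0$, $\alpha=\frac1{64}$ and $G_1=\frac3{64}|y_0|^{-3/2}(I-2e\otimes e)$. The ball $B(y_0,2\rho)$ misses $B(0,R/8)$, and so carries at most half of the mass.

In Cases 1 and 2 take $\sigma'=\rho\sigma/128$. By \eqref{eq:new}, $\|G'\|^2\les\rho^2\sigma_0\sigma$, which is at most $\sigma_0\sigma'$ once $\rho$ is fixed small enough. This gives (a).

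\emph{Case 3: $|y_0|<R/4$.} Then $\Phi(y)\le\frac14|y_0|^{1/2}-\frac14|y|^{1/2}\le-\frac18R^{1/2}$ for $R\le|y|\le1$. Let $y_*$ maximize $\Phi(y)+20\,\hat k\cdot y+4|y|^2/R$ on $|y|\le3R$. Since $96R<\frac18R^{1/2}$, we have $|y_*|<R$. Thus \eqref{eq:zoom} holds with $\rho=R$, $\alpha=4/R$, $G_1=0$ and $\eta=20\hat k+8y_*/R$. By \eqref{eq:new} we may take $\sigma'=\min(2\sigma,\sigma_0)$, and $\|G'\|\le\|G\|$. If $\sigma=\sigma_0$, then $\|G\|\le\sigma_0$ and $\zeta\cdot\hat k\ge(12-2R)\sigma_0$. This gives (b).
\end{proof}

\begin{lemma}\label{lem:nocontact}
There is $\gamma\in(0,\frac1{100d}]$ such that the following holds for $\Lambda=K^\gamma$ and large $K$. If $N\le\Lambda^{1/2}$, there is no contact with $r=K$, $\sigma=\Lambda^{-14}$ and $\Lambda^{-5}\le|k|\le1$.
\end{lemma}
\begin{proof}
Suppose there is one, and apply Lemma~\ref{lem:step} a total of $n=\lceil C_1\log\Lambda\rceil$ times, with $C_1$ to be chosen. For some $C_2\ge1$ depending on $C_1$ but not on $\gamma$, all the resulting contacts satisfy
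\[
r/K,\ \sigma,\ t_k,\ |k|,\ |k|^{-1}\ \ge\ \Lambda^{-C_2}.
\]
Each of them gives \eqref{eq:touch} on the ball of radius $rt_k$, which lies in its ellipsoid, with
\[
a=t_k|k|\sigma/r,\qquad Q=r^{-1}t_k|k|\,S_k^{-1}GS_k^{-1}.
\]
We have $\|Q\|\le a/(\sigma t_k^2)$, $a\,rt_k\le|k|$ and $a(rt_k)^2\ge K\Lambda^{-6C_2}$. If $\gamma$ is small in terms of $C_2$, Lemma~\ref{lem:improve} applies with $\Theta=\Lambda^{3C_2}$. So every mass lies between $\la k\ra^b\Lambda^{-1/2}$ and $\Lambda^{1/2}$. In particular $|k|\le\Lambda^{1/b}$ throughout.

Let $n_1$ count the steps of type (a), $n_2$ those of type (b) with $\sigma<\sigma_0$, and $n_3$ the remaining ones. The bounds on the mass give $n_1\le\log_2\Lambda$. The nonnegative integer $\lceil\log_2(\sigma_0/\sigma)\rceil$ drops by one in each of the $n_2$ steps, and rises by $O(1)$ in each of the $n_1$ steps. Hence $n_2\les\log\Lambda$. Finally
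\[
\Lambda^{-5}2^{-n_1-n_2}(1+\sigma_0)^{n_3}\le\Lambda^{1/b},
\]
so $n_3\les\log\Lambda$. These constants do not depend on $C_1$, and we have a contradiction for large $C_1$.
\end{proof}

So far the smallness of $\|\hat g\|_S$ has not been used. It enters in the next lemma, which confines $u$ to a pyramid.

\begin{lemma}\label{lem:pyramid}
There is $m_0\in(0,\frac1{4d^2}]$ with the following property. Let $0<m\le m_0$ and suppose that $\theta:=m/(2dN)\ge1/K$. Then, after a rigid motion,
\begin{equation}\label{eq:geo}
\mu\{x_1>0\}\ge m,\qquad\mu(\Gamma(\theta,0)^c)\le4d^2m,
\end{equation}
\begin{equation}\label{eq:outside}
\|u\|_{Y(\Gamma(\theta/2,\,2K^8)^c)}\les e^{-K}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:holder}, \eqref{eq:free} and \eqref{eq:stand}, $\mu(\R^d)\ge2m_0$ if $m_0$ is small. Let
\[
\Omega_y=\big\{\omega\in S^{d-1}:\ m\le\mu\{x:(x-y)\cdot\omega>0\}\le2m\big\}.
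\]
Since $\mu$ is absolutely continuous, $\mu\{y:\omega\in\Omega_y\}=m$ for each $\omega$. By Fubini, $|\Omega_y|\ge|S^{d-1}|m/N$ for some $y$, which we move to the origin.

Let $\mathcal C$ be the convex cone generated by $\Omega_0$. The set $\{t\omega:0<t\le1,\ \omega\in\Omega_0\}$ has volume at least $2\theta|S^{d-1}|$. The points of the convex set $\mathcal C\cap B(0,1)$ within distance $\theta$ of its boundary have volume at most $\theta|S^{d-1}|$. So some such $t\omega$, and therefore $\omega$ itself, is the center of a closed ball of radius $\theta$ in $\mathcal C$. Rotate $\omega$ to $e_1$. By Carath\'eodory's theorem each vector $e_1\pm\theta e_j$ is a nonnegative combination of $d$ elements of $\Omega_0$. Hence $\mu\{x_1\pm\theta x_j>0\}\le2dm$, which proves \eqref{eq:geo}.

Let $J=\lceil K\rceil$, and for $0\le j\le J$ let $a_j$ be the $Y$ norm of $u$ outside $\Gamma(\theta-\frac{j\theta}{2J},jK^7)$. These pyramids contain $\Gamma(\theta,0)$, and $\|g\|_X\le3K$. By Lemma~\ref{lem:cone}, \eqref{eq:holder} and \eqref{eq:geo},
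\[
a_{j+1}\le Cm^{1/p_d}a_j+Ce^{-K}\le e^{-1}a_j+Ce^{-K}
\]
if $m_0$ is small. Since $a_0\le1$, we get $a_J\les e^{-K}$.
\end{proof}

If $\mu$ is spread out, much of the mass in $\{x_1>0\}$ lies in the region covered by \eqref{eq:outside}. In general it may all be near the vertex. The following proposition deals with this.

\begin{prop}\label{prop:half}
If $N\le K^{\gamma/2}$, there is a half-space $E$ with
\[
\mu(E)\ge M^{-4d},\qquad\|u\|_{Y(E)}\le\exp(-K+M^2K^{1-\gamma}).
\]
\end{prop}
\begin{proof}
Put $\Lambda=K^\gamma$ and $T=K/\Lambda$. Apply Lemma~\ref{lem:pyramid} with $m=M^{-4d}$, and let $E=\{x_1>0\}$. Note that $\theta\ge44M/\Lambda$ for large $K$.

\emph{Step 1: shrinking the pyramid.} Let $\theta/4\le\vartheta\le\theta/2$, $K\Lambda^3\le s\le3K^8$ and $t\ge0$. We claim that if $\psi\le-K+t$ outside $\Gamma(\vartheta,s)$, then $\psi\le-K+t+T$ outside $\Gamma(\vartheta-\Lambda^{-1},s/2)$.

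Suppose this fails at $x_*$. Then $\ell(x_*)>s/2$ for one of the functions $\ell(x)=x_1\pm(\vartheta-\Lambda^{-1})x_j$, and $\mu\{\ell>0\}\le4d^2m$ by \eqref{eq:geo}. On the compact set $Z=\Gamma(\vartheta,s)\cap\{\ell\ge0\}$ we have $\ell\le s$ and $|x|\le2d\Lambda s$. Define
\[
\beta=\frac1{32d^2\Lambda^2s^2},\qquad\varrho(x)=\frac{\ell(x)}s+\beta|x|^2-\frac14,\qquad\phi=-\frac T{4\varrho}.
\]
Consider $\psi+\phi$ on $\{\ell\ge0,\ \varrho>0\}$. It exceeds $-K+t$ at $x_*$, is less than $-K+t$ outside $Z$, and tends to $-\infty$ as $\varrho\to0$. So it attains its maximum at some $x_0\in Z$. Since $\beta|x_0|^2\le\frac18$ and $\phi(x_0)\ge-2K$,
\[
\ell(x_0)>s/8,\qquad\frac1{8\Lambda}\le\varrho_0:=\varrho(x_0)\le1 .
\]
Let $n=\nabla\varrho(x_0)$, so that $\frac1{2s}\le|n|\le\frac2s$. Let $F=T/(4\varrho_0^2)$, so that $T/4\le F\le16K\Lambda$. For $|x|\le r:=s/(100\Lambda)$ we have $\ell(x_0+x)>0$, and $h=n\cdot x+\beta|x|^2$ satisfies $|h|\le\varrho_0/2$. Hence
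\begin{align*}
\phi(x_0+x)-\phi(x_0)&=F\Big(h-\frac{h^2}{\varrho_0+h}\Big)\ge F(h-16\Lambda h^2)\\
&\ge F\big(n\cdot x+\tfrac34\beta|x|^2-32\Lambda(n\cdot x)^2\big).
\end{align*}
Thus \eqref{eq:touch} holds with
\[
k=Fn,\qquad a=F\beta/4,\qquad Q=F\big(\tfrac\beta2I-32\Lambda\,n\otimes n\big).
\]
Since $|k|\le32\Lambda^{-2}$, we have $32\Lambda|n|^2|k|^2\le\beta/2$, and so $Q$ is admissible at $k$. Also $\|Q\|\les\Lambda^3a$, $ar\le|k|$ and $ar^2\gtrsim K\Lambda^{-5}$. Lemma~\ref{lem:improve} with $\Theta=\Lambda^4$ gives $M^{-3d}\le\mu\{\ell>0\}\le4d^2M^{-4d}$, which is false. This proves the claim.

By \eqref{eq:outside} we may start from $\vartheta=\theta/2$, $s=3K^8$, $t=T$. After at most $11M$ applications of the claim,
\begin{equation}\label{eq:narrow}
\psi\le-K+12MT\quad\text{outside }\Gamma(\Lambda^{-1},s_0),\qquad s_0=K\Lambda^3 .
\end{equation}

\emph{Step 2: the vertex.} Suppose that $\psi>-K+(12M+3)T$ at some point with $x_1\ge0$. Put $D=K\Lambda^6$ and $a=T/D^2$. By \eqref{eq:narrow} this point lies in the set $\{|x|\le D,\ x_1\le2s_0\}$. Let $y$ maximize
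\[
\psi(x)+\Lambda^{-4}x_1+a|x|^2
\]
on that set. The last two terms add up to at most $3T$, so $y\in\Gamma(\Lambda^{-1},s_0)$ by \eqref{eq:narrow}. Since $\psi\le1$, also $y_1\ge-K\Lambda^4$. Hence $y_1\le s_0$ and $|y|\les K\Lambda^5$, and the set contains $B(y,K)$.

So \eqref{eq:touch} holds at $y$ with $r=K$, $Q=0$ and $k=\Lambda^{-4}e_1+2ay$, where $|2ay|\le\Lambda^{-7}$. Since $aK=\Lambda^{-13}$, it follows that $(y,k,K,\Lambda^{-14})$ is a contact with $G=0$. This contradicts Lemma~\ref{lem:nocontact}.

Therefore $\psi\le-K+(12M+3)T$ on $E$. Cover $E\cap\Gamma(\theta/2,2K^8)$ by at most $K^C$ balls of radius $1/K$ centered in $E$, and use \eqref{eq:outside} on the rest of $E$.
\end{proof}

\section{The perturbed resolvent}\label{sec:perturb}

Removing the potential piece by piece leads to an a priori estimate, which holds for complex potentials as well.

\begin{prop}\label{prop:apriori}
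Let $V$ be complex-valued, $N\ge1$ and $\mu(\R^d)\le N$. For $g\in C_c^\infty$ and $u=R_0g$,
\begin{equation}\label{eq:apriori}
\|u\|_Y\le e^{2K_0}\big(\|g+Vu\|_X+\|\hat g\|_S\big)
\end{equation}
with $K_0=CN^{2/\gamma}$. There is also $C'$ such that \eqref{eq:apriori} holds with $K_0=C'N$, provided every ball of radius $(2C'N)^{10}$ has $\mu$-measure at most $m_0/2$.
\end{prop}
\begin{proof}
Suppose not, so that \eqref{eq:stand} holds with $K=2K_0$ after normalization. As long as \eqref{eq:stand} holds with some $K\in[K_0,2K_0]$, take $E$ from Proposition~\ref{prop:half} and replace $V$ by $1_{E^c}V$. By \eqref{eq:holder}, condition \eqref{eq:stand} then holds with $K$ replaced by $K-2M^2K^{1-\gamma}$. The total mass drops by at least $(\log2K_0)^{-4d}$.

Since $N\le K_0^{\gamma/2}$, the total decrease of $K$ in $\lfloor N(\log2K_0)^{4d}\rfloor+1$ steps is less than $K_0$ when $C$ is large. So all these steps can be performed. They remove more mass than there is, which is a contradiction.

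For the second statement use Lemma~\ref{lem:pyramid} with $m=m_0$, and let $E=\{x_1>0\}\setminus\Gamma(\theta/2,2K^8)$. The part of $\{x_1>0\}$ that was discarded lies in $B(0,K^{10})$. So $m_0/2\le\mu(E)\le1$, and $\|Vu\|_{X(E)}\les e^{-K}$ by \eqref{eq:outside}. Each step now lowers $K$ by a bounded amount, and at most $2N/m_0$ steps are possible. For large $C'$ this is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:diffuse}]
Take $\lambda=1$. In Theorem~\ref{thm:main} let $N=1+\mu(\R^d)$ and $A=2/\gamma$. Let $\Xi$ denote $e^{CN^A}$ in the first theorem and $e^{CN}$ in the second, where $C$ may increase from line to line.

We may assume that $V\in C_c^\infty$. Indeed, choose real $V_n\in C_c^\infty$ converging to $V$ in $L^p+L^{p_d}$. The associated measures satisfy $\mu^{(n)}(E)\le C\mu(E)+o(1)$ uniformly in $E$, so the hypotheses persist up to constants. Moreover $V_n\to V$ in norm as operators $H^1\to H^{-1}$. Hence $R_{V_n}(z)\to R_V(z)$ as operators $X\to Y$ for each nonreal $z$.

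Fix $f,h\in C_c^\infty$. By the classical theory for such $V$ (see \cite{Ag}, \cite[Section XIII.8]{RS}), $F(z)=\la R_V(z)f,h\ra$ extends continuously from the upper half-plane to $(0,\infty)$. Also $u=R_V(1+i0)f$ satisfies $u=R_0g$ with $g=f-Vu\in C_c^\infty$. Since $V$ is real,
\[
c\|\hat g\|_S^2={\rm Im}\la R_0g,g\ra={\rm Im}\la u,f\ra\le\|u\|_Y\|f\|_X .
\]
Inserting this in \eqref{eq:apriori} gives $\|u\|_Y\le\Xi\|f\|_X$. Rescaling from an energy in $[\frac12,2]$ changes norms, masses and radii by bounded factors. Therefore
\[
|F(z)|\le\Xi\|f\|_X\|h\|_X\quad\text{for }z\in[\tfrac12,2].
\]

Because $p>\frac d2$, the Gagliardo--Nirenberg inequality gives $|V|\le\frac12(-\Delta+CN^C)$ in the sense of forms. With $X\subset H^{-1}$ and the spectral theorem, this implies
\[
|F(z)|\le CN^C\big(1+({\rm Im}\,z)^{-1}\big)\|f\|_X\|h\|_X\quad\text{for }\tfrac12\le{\rm Re}\,z\le2,\ {\rm Im}\,z>0 .
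\]
This settles $z=1+i\eps$ with $\eps\ge\frac12$. For $\eps<\frac12$, apply the maximum principle to $(z-\frac12)(z-2)F(z)$ on the upper half-disc with diameter $[\frac12,2]$. On its arc, $|(z-\frac12)(z-2)|=\frac32{\rm Im}\,z$. We conclude that $\|R_V(1+i\eps)\|_{X\to Y}\le\Xi$ for all $\eps>0$, and both theorems follow.
\end{proof}

\section{Lower bounds on the perturbed resolvent}\label{sec:more}

It remains to prove Proposition~\ref{prop:sharp}. Let $V$ be bounded, $u\in H^2\cap L^{q_d'}$ and $f=(-\Delta+V-1)u$. Letting $\eps\to0$ in $u=R_V(1+i\eps)(f-i\eps u)$ shows that
\begin{equation}\label{eq:quasi}
\mathcal R(V)\ge\|u\|_{q_d}/\|f\|_{q_d'}.
\end{equation}
For part 1 we truncate the example of Ionescu and Jerison~\cite{IJ}, in the form given to it by Frank and Simon~\cite[Theorem 2.1]{FSi}.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
For large $n$ let
\[
\varrho=\big(n^2+(2x_1-\sin2x_1)^2+|x'|^4\big)^{1/2},\qquad w=\varrho^{-2d},\qquad u=w\sin x_1 .
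\]
Then $(-\Delta+V_n-1)u=0$, where $V_n=\Delta w/w+2\cot x_1\,\partial_1w/w$. Since $\partial_1w$ contains the factor $\sin^2x_1$, differentiation gives $|V_n|\les1/\varrho$. Moreover $|\{\varrho\le t\}|\les t^{p_d}$.

For $J\ge1$ put $V=V_n1_{\{\varrho\le ne^J\}}$. Then $\|V\|_{p_d}^{p_d}\les J$, $\|V\|_\infty\les1/n$ and $f=(V-V_n)u$. Using $p_d/q_d=p_d/q_d'-1=\frac{d-1}4$, we find
\[
\|u\|_{q_d}\gtrsim n^{-2d+\frac{d-1}4},\qquad\|f\|_{q_d'}\les(ne^J)^{-2d+\frac{d-1}4}.
\]
So $\mathcal R(V)\gtrsim e^J$ by \eqref{eq:quasi}, and part 1 follows on taking $J$ to be a small multiple of $N$. For $s>p_d$ the norms $\|V\|_s$ stay bounded as $J\to\infty$, which gives the first case of part 2.

Finally let $d\ge3$ and $0<h<1$. Put
\[
U_h=(h^2+|x|^2)^{\frac{2-d}2},\qquad V=-d(d-2)h^2(h^2+|x|^2)^{-2}.
\]
Then $(-\Delta+V)U_h=0$, and $\|V\|_{d/2}$ does not depend on $h$. Take $u=\chi U_h$, with a fixed cutoff $\chi$ equal to one near the origin. Then $\|f\|_{q_d'}\le\|u\|_{q_d'}+C$. As $h\to0$ we have $\|u\|_{q_d}\to\infty$, because $(d-2)q_d>d$, while $u$ stays bounded away from the origin. H\"older's inequality on small balls gives $\|u\|_{q_d'}=o(\|u\|_{q_d})$. Hence $\mathcal R(V)\to\infty$ by \eqref{eq:quasi}.
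\end{proof}

\end{document}
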